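\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[H\"older stability in finite time]{H\"older stability in finite time for Gel'fand's inverse problem on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

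\begin{abstract}
We study the stability of Gel'fand's inverse problem on a closed Riemannian manifold. The data are the waves generated in an open set $\cS$ and recorded on an open set $\cR$ during a fixed finite time. We prove that near every metric of negative sectional curvature these data determine the metric, up to a diffeomorphism, with H\"older stability of any exponent below one. The sets $\cS$ and $\cR$ are arbitrary: they may be small, disjoint, and missed by many geodesics. When $\cS=\cR$, and for arbitrary sets on surfaces, the estimate is global in classes of bounded geometry. The proof recovers the high frequencies of the metric from singly scattered waves. A reparametrization argument of Yomdin type produces rays along which all competing scattering events are negligible in high Sobolev norms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(M,g)$ is a smooth, closed and connected Riemannian manifold of dimension $n\geq2$. For a source $F$, let $u^F$ solve
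\begin{equation}\label{wave}
\begin{cases}
(\partial_t^2-\Delta_g)u=F & \text{in }(0,\infty)\times M,\\
u|_{t=0}=\partial_tu|_{t=0}=0 & \text{in }M.
\end{cases}
\end{equation}
Given non-empty open sets $\cS,\cR\subset M$ and $T>0$, the measurements are described by the source-to-solution operator
\[
\Lambda_g^T:F\mapsto u^F|_{(0,T)\times\cR},\qquad F\in C_0^\infty((0,T)\times\cS).
\]
Gel'fand's inverse problem is to recover $(M,g)$ from this operator. We ask how an error in $\Lambda_g^T$ affects the recovered metric.

Uniqueness for $\cS=\cR$ follows from the boundary control method \cite{Bel,BK,Ta}; see \cite{HLOS} for interior data. For disjoint sets and $T=\infty$, uniqueness is known under lower bounds for eigenfunctions \cite{LO,LNOY,Yl}, and it can fail without them \cite{Yl}. Such bounds hold on negatively curved surfaces \cite{DJN}.

Stability is less well understood. For $\cS=\cR$, continuity of the inverse map goes back to \cite{AKKLT}, and the known general estimates are doubly logarithmic \cite{BKL,BILL}; see \cite{HL} for a recent account. A H\"older estimate cannot be expected in every geometry, since the recovery of a potential in a shadow region is exponentially unstable \cite{BLOS}. H\"older estimates were obtained for generic simple metrics \cite{SU05} and under a convex foliation condition \cite{SUV}; see also \cite{BZ}. The result closest to ours is due to Arnaiz and Guillarmou \cite{AG}, who allow a hyperbolic trapped set. They recover a potential or a conformal factor from waves measured on the whole of a strictly convex boundary for an infinite time.

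These works leave open whether a metric can be recovered with H\"older stability from finite time measurements on an arbitrarily small set. We show that this is the case on every negatively curved manifold, even if the sources and the receivers are far apart.

\subsection{Main results}
For an integer $N\geq0$, we write $\|\cdot\|_N$ for the operator norm from $H_0^N((0,T)\times\cS)$ to $H^{-N}((0,T)\times\cR)$. This norm becomes weaker as $N$ grows.

\begin{theorem}\label{thm:local}
Let $(M,g_0)$ have negative sectional curvature, and let $\cS,\cR\subset M$ be non-empty open sets. Then there is $T>0$ with the following property. For all $\mu\in(0,1)$ and integers $m,N\geq1$, there are $k$, $\eps>0$ and $C$ such that, for any smooth metrics $g_1,g_2$ with $\|g_i-g_0\|_{C^k}<\eps$, some diffeomorphism $\psi$ of $M$ satisfies
\begin{equation}\label{main}
\|\psi^*g_2-g_1\|_{C^m(M)}\leq C\,\|\Lambda_{g_1}^T-\Lambda_{g_2}^T\|_N^{\mu}.
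\end{equation}
\end{theorem}

No genericity, analyticity, geometric control or eigenfunction bound is assumed. On the other hand, the curvature cannot be allowed to vanish; see Example \ref{ex:torus}.

We next remove the assumption that the metrics are close. Fix positive numbers $A_0,A_1,\dots$, and let $\mathcal M$ be the class of closed connected $n$-manifolds with
\[
\operatorname{diam}\leq A_0,\qquad \operatorname{inj}\geq 1/A_0,\qquad |\nabla^j\mathrm{Rm}|\leq A_j\quad(j\geq0).
\]
Fix also $0<r_0<1/A_0$. On each manifold, let $\cS$ and $\cR$ be geodesic balls of radius $r_0$, identified with a ball $\mathbb B\subset\mathbb R^n$ by normal coordinates. The data of two manifolds can then be subtracted.

\begin{theorem}\label{thm:global}
For all $\mu\in(0,1)$ and $m,N\geq1$, there are $T,\delta_0,C>0$ such that the following holds. Let $(M_1,g_1),(M_2,g_2)\in\mathcal M$, where $g_1$ has sectional curvature at most $-1/A_0$. Suppose that either $n=2$, or $\cS=\cR$ with the same coordinates on each manifold. If $\|\Lambda^T_{g_1}-\Lambda^T_{g_2}\|_N\leq\delta_0$, then \eqref{main} holds for some diffeomorphism $\psi:M_1\to M_2$, with the $C^m$ norm defined by $g_1$.
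\end{theorem}

For disjoint sets in dimension $n\geq3$ we prove only the local statement, and in both theorems the time $T$ is not explicit. Theorem \ref{thm:global} also applies to the finite spectral data studied in \cite{BKL}, where the rate is doubly logarithmic under weaker geometric assumptions.

\begin{corollary}\label{cor:spectral}
Let $M_1,M_2$ be as in Theorem \ref{thm:global}, with $\cS=\cR$. Let $\lambda^i_1\leq\lambda^i_2\leq\cdots$ be the eigenvalues of $-\Delta_{g_i}$, and let $\phi^i_j$ be corresponding orthonormal eigenfunctions. Suppose that
\[
\|g_1-g_2\|_{C^0(\mathbb B)}+|\lambda_j^1-\lambda_j^2|+\|\phi_j^1-\phi_j^2\|_{L^2(\mathbb B)}\leq\delta,\qquad 1\leq j\leq J.
\]
If $J\delta+J^{-N}$ is small enough, then $\|\psi^*g_2-g_1\|_{C^m}\leq C(J\delta+J^{-N})^\mu$ for some diffeomorphism $\psi$. The constants depend only on $\mathcal M,r_0,\mu,m,N$.
\end{corollary}

\subsection{Outline of the paper}
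Transmitted waves give the integrals of a perturbation of the metric over geodesics from $\cS$ to $\cR$. In finite time these integrals can miss singularities, for instance those conormal to a trapped geodesic on a surface. We therefore also use singly scattered waves, whose microlocal analysis goes back to Beylkin \cite{Bey} and Rakesh \cite{Ra}. The difficulty is that an incoming and an outgoing ray may meet several times with the same total travel time, so that several scattering events can cancel. In seismic imaging this is usually excluded by the traveltime injectivity condition \cite{NS,KSV}; see \cite{St} for an analysis of its failure.

We allow such events and separate them by frequency. In Section \ref{sec:geo} we find, for every covector, broken geodesics along which the desired event has strictly the smallest deflection. This uses a version of Yomdin's reparametrization argument \cite{Yo}, close to the one in \cite{Bur}. In Section \ref{sec:lin} we deduce an elliptic estimate for the linearized problem in high Sobolev norms, and we remove its lower order term by tensor tomography. In Section \ref{sec:nonlin} we pass to the nonlinear problem by interpolation, as in \cite{SU09,GL}, and prove the main results.

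\section{Visibility by broken geodesics: Condition (V)}\label{sec:geo}

In this section $(M,g)$ has sectional curvature in $[-b^2,-a^2]$, where $0<a\leq b$. We identify vectors and covectors, and write $\gamma_\xi$ for the geodesic with initial velocity $\xi$.

\begin{definition}
Let $\zeta,\xi\in S_xM$, let $\sigma$ be the reflection of $T_xM$ in $\zeta^\perp$, and suppose that $\sigma\xi\neq\xi$. A time $t$ is a \emph{crossing} if $\gamma_\xi(t)=\gamma_{\sigma\xi}(t)$. Its \emph{deflection} is $|\dot\gamma_\xi(t)-\dot\gamma_{\sigma\xi}(t)|$. We call $\xi$ \emph{admissible} for $(x,\zeta)$ if $\langle\xi,\zeta\rangle<0$ and there are $t_-<0<t_+$ such that
\begin{itemize}
\item[(i)] $\gamma_\xi(t_-)\in\cS$ and $\gamma_{\sigma\xi}(t_+)\in\cR$;
\item[(ii)] every crossing in $[t_-,t_+]\setminus\{0\}$ has deflection greater than $|\xi-\sigma\xi|$.
\end{itemize}
\end{definition}

Deflections are positive, so crossings are isolated. Our goal is the following.

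\begin{proposition}\label{prop:V}
Any non-empty open sets $\cS,\cR$ satisfy the condition
\begin{equation}\label{V}\tag{V}
\text{for every $(x,\zeta)\in SM$, the admissible $\xi$ contain a set of positive measure.}
\end{equation}
\end{proposition}

\subsection{Polar coordinates and escaping geodesics}
Fix $(x,\zeta)$ and a lift $\tilde x$ of $x$ to the universal cover $\widetilde M$. Write $y=\exp_{\tilde x}(r(y)\Theta(y))$ with $\Theta(y)\in S_xM$, and $dV=\cJ\,dr\,d\xi$. Let $\Phi_t$ be the flow of $\nabla r$.

On $\{r\geq1\}$, Hessian comparison gives $a\leq\nabla^2r\leq b\coth(br)$ on $(\nabla r)^\perp$. Hence the radial projection to the sphere $\{r=t\}$ has differential of norm at most $e^{-a(r-t)}$ where $r\geq t$. Moreover, as long as we stay in $\{r\geq1\}$,
\begin{equation}\label{comparison}
\|d\Theta\|\leq Ce^{-ar},\qquad \|d\Phi_{-t}\|\leq1,\qquad\|d\Phi_t\|\leq Ce^{bt}\qquad(t\geq0).
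\end{equation}

\begin{lemma}\label{lem:bounded}
The tensors $\nabla^jr$, $j\geq1$, and $\nabla\log\cJ$ are bounded on $\{r\geq1\}$.
\end{lemma}

\begin{proof}
Let $j\geq3$ and $W=\nabla^jr$. Differentiating $|\nabla r|^2=1$ a total of $j$ times and commuting derivatives gives
\[
\nabla_{\partial_r}W+\sum_{i=1}^jU_iW=R_j.
\]
Here $U_i$ is $\nabla^2r$ acting on the $i$th index, and $R_j$ is a polynomial in the curvature, its derivatives, and $\nabla^ir$ with $1\leq i<j$. By induction, $R_j$ is bounded. Since $W(\partial_r,\dots,\partial_r)=0$, we have $\sum_i\langle U_iW,W\rangle\geq a|W|^2$. Thus $\frac12\partial_r|W|^2\leq-a|W|^2+C|W|$, and $W$ is bounded.

Next, $\partial_r\log\cJ=\Delta r$. Integrate this from $r=1$ and differentiate the result. The gradient of $\Delta r$ is bounded and the radial projections contract exponentially, so $\nabla\log\cJ$ is bounded.
\end{proof}

The next lemma is a standard escape estimate. We include a short proof.

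\begin{lemma}\label{lem:escape}
Let $O\subset M$ be open and non-empty, and let $W_t$ be the set of $\xi\in S_xM$ with $\gamma_\xi([1,t])\cap O=\emptyset$. Then $|W_t|\leq Ce^{-ct}$ for some $c,C>0$.
\end{lemma}

\begin{proof}
Choose a ball $B(o,3\eps)\subset O$ with $\eps<1$. The distance $d_t(\xi,\xi')$ between $\exp_{\tilde x}t\xi$ and $\exp_{\tilde x}t\xi'$ is non-decreasing in $t$. Let $V_t$ be the open $\eps$-neighbourhood of $W_t$ for $d_t$. The sets $V_t$ decrease, and for $\xi\in V_t$ the segment $\gamma_\xi([1,t])$ misses $B(o,\eps)$.

Let $t\geq5$. Take a maximal set $\{\xi_i\}\subset W_t$ that is $\eps$-separated for $d_t$, and put $y_i=\exp_{\tilde x}t\xi_i$. The sets $\{d_t(\cdot,\xi_i)<2\eps\}$ cover $V_t$. By Lemma \ref{lem:bounded},
\[
|V_t|\leq\sum_i\int_{B(y_i,3)}\cJ^{-1}dV\leq C\sum_i\cJ(y_i)^{-1}.
\]
Choose a lift $o_i$ of $o$ within distance $\operatorname{diam}M$ of $\Phi_L(y_i)$. If $L$ is large, independently of $t$, then $B(o_i,\eps)\subset\{t<r<t+2L\}$, and $D_i=\Theta(B(o_i,\eps))$ lies in $\{d_t(\cdot,\xi_i)<\eps/2\}$. So the $D_i$ are disjoint subsets of $V_t\setminus V_{t+2L}$. Lemma \ref{lem:bounded} gives $|D_i|\geq c\cJ(y_i)^{-1}$. Therefore $|V_{t+2L}|\leq(1-c')|V_t|$ for a fixed $c'>0$.
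\end{proof}

\subsection{The area of the set of crossings}
Let $\Gamma$ be the deck group, and put
\[
\Psi=\exp_{\tilde x}\circ\,\sigma\circ\exp_{\tilde x}^{-1},\qquad
Z_\alpha=\{y:\Psi y=\alpha y\},\qquad Z=\bigcup_{\alpha\in\Gamma\setminus\{1\}}Z_\alpha .
\]
For $\xi\neq\sigma\xi$, a time $t>0$ is a crossing exactly when $\exp_{\tilde x}t\xi\in Z$.

For $\alpha\neq1$, the closed set $Z_\alpha$ lies in the bisector $H_\alpha=\{r=r\circ\alpha\}$. On $H_\alpha$ the unit vectors $v_1=\nabla r$ and $v_2=\nabla(r\circ\alpha)$ are different, since otherwise $\tilde x=\alpha^{-1}\tilde x$. Thus $H_\alpha$ is a smooth hypersurface with unit normal $\nu=(v_1-v_2)/|v_1-v_2|$. At a point of $Z_\alpha$ the deflection is
\begin{equation}\label{deflection}
|v_1-v_2|=2\langle\nabla r,\nu\rangle .
\end{equation}

\begin{lemma}\label{lem:area}
For every $\eps>0$ there are $\rho_0,C>0$ such that
\[
\mathcal H^{n-1}(Z\cap B(y_0,\rho))\leq Ce^{\eps r(y_0)}\rho^{n-1},\qquad r(y_0)\geq3,\quad \rho\leq\rho_0 .
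\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to curves.} The map $\alpha^{-1}\Psi$ fixes $Z_\alpha$ pointwise. At a density point of $Z_\alpha$ in $H_\alpha$, its differential is therefore the identity on $TH_\alpha$. It also sends $v_1$ to $v_2$, so it is the orthogonal reflection in $TH_\alpha$. Let $Z^*$ be the set of these density points, for all $\alpha\neq1$. It has full $\mathcal H^{n-1}$ measure in $Z$.

Use normal coordinates at $y_0$, with $\rho_0$ small. Consider the segments $c_0:I\to B(y_0,\rho)$ that are parallel to a coordinate axis and have coordinate speed $1/2$. They satisfy $|c_0'|\leq1$ and $|I|\leq4\rho_0$. At each point of $Z^*$, one of the $n$ axes satisfies $|\langle c_0',\nu\rangle|\geq1/(4\sqrt n)$. By the area formula for the projections along the axes, it suffices to prove that
\[
E=\{t\in I:\ c_0(t)\in Z^*,\ |\langle c_0'(t),\nu\rangle|\geq1/(4\sqrt n)\}
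\]
has at most $Ce^{\eps r(y_0)}$ points.

\emph{Step 2: factorization.} We will choose an integer $q\geq3$, then $L\geq1$, and then $\rho_0$. Let $k$ be the integer with $2\leq r(y_0)-kL<L+2$. On $B(y_0,\rho)$ we have
\[
\Psi=(\Phi_L)^k\circ\Psi\circ(\Phi_{-L})^k,
\]
where the middle factor is used only on $\{r\leq L+3\}$. The differentials of these $2k+1$ factors have norm at most $A=Ce^{bL}$, with $C\geq1$ independent of $L$. By Lemma \ref{lem:bounded}, their derivatives of order at most $q$ are bounded in terms of $q$ and $L$.

Let $c_j$ be the image of $c_0$ under the first $j$ factors. On $E$ we have $|c_{2k+1}'|=|c_0'|$ by Step 1. Since $\|d\Phi_{-L}\|\leq1$, it follows that
\begin{equation}\label{slow}
|c_j'|\leq1\quad\text{on }E,\qquad 0\leq j\leq2k+1.
\end{equation}

\emph{Step 3: subdivision.} Embed $M$ isometrically in a Euclidean space, and regard the $c_j$ as curves in that space by projecting them to $M$. Call an interval $I'\subset I$ \emph{$j$-tame} if it is a point or if
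\[
\sup_{I'}|c_j^{(i)}|\leq2|I'|^{1-i},\qquad1\leq i\leq q.
\]
For small $\rho_0$, the interval $I$ is $0$-tame. We claim that if $I'$ is $(j-1)$-tame, then $E\cap I'$ is covered by at most $C_qA^{1/(q-1)}$ intervals that are $j$-tame. Here and below, $C_q$ depends only on $q$.

By the chain rule, on $I'$ we have
\[
|c_j^{(q)}|\leq(2A+C(q,L)\rho_0)|I'|^{1-q}\leq3A|I'|^{1-q}
\]
if $\rho_0$ is small. Cut $I'$ into $\lceil(12A)^{1/(q-1)}\rceil$ equal intervals $I''$, so that $|c_j^{(q)}|\leq\frac14|I''|^{1-q}$. Let $p$ be the Taylor polynomial of $c_j'$ of degree $q-2$ at a point of $I''$. Then
\[
|(c_j'-p)^{(i)}|\leq\tfrac14|I''|^{-i}\quad\text{on }I'',\qquad0\leq i\leq q-1.
\]
By \eqref{slow}, $E\cap I''$ lies in $I''\cap\{|p|\leq5/4\}$, which is a union of at most $q$ intervals $I'''$. On each of them $|c_j'|\leq3/2$. Markov's inequality for $p$ gives $|c_j^{(i)}|\leq C_q|I'''|^{1-i}$ for $2\leq i\leq q$. Cutting $I'''$ into $\lceil C_q\rceil$ equal parts proves the claim.

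\emph{Step 4: counting.} By induction, $E$ is covered by at most $(C_qA^{1/(q-1)})^{2k+1}$ intervals that are $(2k+1)$-tame. Since $k\leq r(y_0)/L$, this number is at most $Ce^{\eps r(y_0)}$ if first $q$ and then $L$ are large.

Put $e=c_{2k+1}-c_0$. The bound on $c_{2k+1}''$ allows us to cut each of these intervals into a bounded number of pieces on which $e'$ varies by less than $1/(2\sqrt n)$. At a point of $E$, Step 1 gives $e=0$ and $|e'|=2|\langle c_0',\nu\rangle|\geq1/(2\sqrt n)$. On a piece containing such a point, the component of $e$ along this value of $e'$ is strictly monotone. Hence each piece contains at most one point of $E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:V}]
For small $\theta>0$, let
\[
\mathcal N=\{\xi\in S_xM:0<|\xi-\sigma\xi|\leq\theta\},\qquad T_\theta=K\log(1/\theta).
\]
The half of $\mathcal N$ where $\langle\xi,\zeta\rangle<0$ has measure at least $c\theta$. By Lemma \ref{lem:escape}, we can fix $K$ so that, for all $\xi$ outside a set of measure $o(\theta)$, the segment $\gamma_\xi([-T_\theta,-1])$ meets $\cS$ and the segment $\gamma_{\sigma\xi}([1,T_\theta])$ meets $\cR$.

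Let $Z'$ be the set of points $\exp_{\tilde x}t\xi\in Z$ with $\xi\in\mathcal N$, $0<t\leq T_\theta$ and deflection at most $\theta$. Negative crossings of $\xi$ correspond to positive crossings of $-\xi$. It is therefore enough to show that $|\Theta(Z')|=o(\theta)$.

For $y\in Z'$ we have $2\operatorname{inj}(M)\leq d(y,\Psi y)\leq C\theta e^{br(y)}$. Hence $e^{-ar(y)}\leq C\theta^{2\beta}$, where $\beta=a/(2b)$. Put $\rho=\theta^{1-\beta}$, and choose a maximal $\rho$-separated set $\{y_i\}\subset Z'$. The balls $B(y_i,\rho/2)$ are disjoint. By \eqref{comparison}, for small $\theta$ they lie in
\[
\{r\leq T_\theta+1,\ |\Theta-\sigma\Theta|\leq2\theta\}.
\]
Integrating $\cJ^{-1}$ over this set and using Lemma \ref{lem:bounded}, we obtain
\[
\rho^n\sum_i\cJ(y_i)^{-1}\leq C\theta T_\theta .
\]
The Jacobian of $\Theta|_{H_\alpha}$ is $\langle\nabla r,\nu\rangle/\cJ$, which is at most $\theta/\cJ$ on $Z'$ by \eqref{deflection}. The balls $B(y_i,\rho)$ cover $Z'$, so the area formula and Lemma \ref{lem:area} give
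\[
|\Theta(Z')|\leq C\theta e^{\eps T_\theta}\rho^{n-1}\sum_i\cJ(y_i)^{-1}\leq C\,T_\theta\,\theta^{1+\beta-\eps K}.
\]
This is $o(\theta)$ if we choose $\eps<\beta/K$.
\end{proof}

\section{Testing the linearized data with waves}\label{sec:lin}

In this section we prove a H\"older estimate for the derivative of $g\mapsto\Lambda^T_g$. The metric $g_0$ has negative curvature, $\cS$ and $\cR$ are small balls with disjoint closures, and $\Omega=\overline{\cS}\cup\overline{\cR}$. The metric $g$ ranges over a $C^\infty$-neighbourhood of $g_0$, which we shrink finitely many times, and all constants are uniform in $g$. We write $\Box=\partial_t^2-\Delta_g$ and $\omega=\sqrt{-\Delta_g}$.

\subsection{An integral identity}
Let $G$ be the operator $F\mapsto u^F$ on $(0,T)\times M$. Its adjoint $G^*$ solves the wave equation backwards from $t=T$. The derivative of $\Delta_g$ in the direction of a symmetric $2$-tensor $h$ is
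\[
Q_hu=-\dv(h\nabla u)+\tfrac12\langle\nabla\tr h,\nabla u\rangle .
\]
Let $B^Th$ be the operator $GQ_hG$, with sources in $\cS$ and observations on $\cR$. Integration by parts gives
\begin{equation}\label{identity}
\big((B^Th)F,F'\big)_{L^2}=\int_0^T\!\!\int_M\big\langle h,\cT(GF,\overline{G^*F'})\big\rangle\,dV dt,
\end{equation}
where $\cT(u,v)=du\odot dv-\frac12\dv(v\nabla u)\,g$ and $\odot$ is the symmetrized product.

\begin{lemma}\label{lem:taylor}
We have $\|B^Th\|_0\leq C\|h\|_{C^1}$. If $\|h\|_{C^1}$ is small, then also
\[
\|\Lambda^T_{g+h}-\Lambda^T_g-B^Th\|_1\leq C\|h\|_{C^1}^2 .
\]
\end{lemma}

\begin{proof}
The operator $G$ gains one spatial derivative. The operator $Q_h$ has norm $O(\|h\|_{C^1})$ from $H^1$ to $H^{-1}$ and from $H^2$ to $L^2$. This gives the first bound. Let $G'$ be the solution operator for $g+h$, and let $D=\Delta_{g+h}-\Delta_g$. Then $G'-G=GDG'$, and so
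\[
G'-G-GQ_hG=G(D-Q_h)G'+GQ_hGDG'.
\]
Here $G'$ maps $H^1_0$ boundedly to $L^2(0,T;H^2)$, and $D-Q_h:H^2\to L^2$ has norm $O(\|h\|_{C^1}^2)$. The second bound follows.
\end{proof}

For a vector field $X$, the invariance of the Laplacian under diffeomorphisms gives $Q_{\cL_Xg}=[X,\Delta_g]=[\Box,X]$. Therefore
\begin{equation}\label{gauge}
GQ_{\cL_Xg}G=XG-GX .
\end{equation}

\subsection{Transmitted waves}
Write $\int_\gamma h=\int h(\dot\gamma,\dot\gamma)\,dt$. Let $I_T(h)$ be the supremum of $|\int_\gamma h|$ over the unit speed $g$-geodesics of length at most $T$ from $\overline\cS$ to $\overline\cR$.

\begin{lemma}\label{lem:xray}
For each $T$, we have $I_T(h)\leq C\|B^{T+2}h\|_1^{1/17}\|h\|_{C^1}^{16/17}$.
\end{lemma}

\begin{proof}
Let $\tau$ be large and $\eps=\tau^{-1/4}$. Let $\gamma:[1,\ell]\to M$ be one of the geodesics above. There are no conjugate points, so we may move its endpoints by $O(\eps)$ until they are at distance at least $4\eps$ from the complements of $\cS$ and $\cR$. This changes $\int_\gamma h$ by $O(\eps\|h\|_{C^1})$.

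Let $u(t)=e^{-i(t-1)\omega}u_0$, where $u_0$ is a normalized coherent state of frequency $\tau$ centred at $\dot\gamma(1)$. On bounded time intervals, $u(t)$ is a wave packet of width $\tau^{-1/2}$ centred at $\dot\gamma(t)$; see \cite{CR}. In particular, $\|\partial_t^iu(t)\|_{H^j}\leq C\tau^{i+j}$, all derivatives of $u(t)$ are $O(\tau^{-\infty})$ outside $B(\gamma(t),\eps)$, and
\[
(Q_hu(t),u(t))_{L^2}=\tau^2h(\dot\gamma(t),\dot\gamma(t))+O(\tau^{3/2}\|h\|_{C^1}).
\]
Take cutoffs at scale $\eps$ as follows. The function $\vartheta(t)$ rises from $0$ to $1$ on $[1,1+\eps]$, and $\tilde\vartheta(t)$ falls from $1$ to $0$ on $[\ell-\eps,\ell]$. The functions $\chi\in C_0^\infty(\cS)$ and $\tilde\chi\in C_0^\infty(\cR)$ equal one within distance $2\eps$ of the endpoints of $\gamma$. The sources $F=\chi\Box(\vartheta u)$ and $F'=\tilde\chi\Box(\tilde\vartheta u)$ are $O(\tau^3)$ in $H^1$. Up to $O(\tau^{-\infty})$, they satisfy $GF=\vartheta u$ and $G^*F'=\tilde\vartheta u$. Hence \eqref{identity} gives
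\[
\Big|\int_\gamma h\Big|\leq C\tau^4\|B^{T+2}h\|_1+C\tau^{-1/4}\|h\|_{C^1}.
\]
Since $\|B^{T+2}h\|_1\leq C\|h\|_{C^1}$, optimizing over large $\tau$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:X}
There is $T_1$ such that $\|X\|_{C^0(\Omega)}\leq C\big(I_{T_1}(h)+\|f\|_{C^0}\big)$ whenever $h=f+\cL_Xg$.
\end{lemma}

\begin{proof}
For a geodesic $\gamma$ from $p$ to $y$, with initial velocity $v$ and final velocity $v'$,
\begin{equation}\label{ends}
\int_\gamma h-\int_\gamma f=2\langle X(y),v'\rangle-2\langle X(p),v\rangle .
\end{equation}
Fix $p\in\overline\cS$ and $y\in\overline\cR$, with lifts $\tilde p$ and $\tilde y$, and first let $g=g_0$. Let $\alpha\in\Gamma$ have an axis with endpoints $\alpha^\pm$ at infinity. Consider the projection of the geodesic from $\tilde p$ to $\alpha^j\tilde y$. As $j\to\infty$, the vector $v$ tends to the direction from $\tilde p$ towards $\alpha^+$, and $v'$ tends to the direction at $\tilde y$ pointing away from $\alpha^-$.

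Closed geodesics are dense in $SM$, so the pairs $(\alpha^-,\alpha^+)$ are dense. Hence the pairs $(v,v')$ are dense in $S_pM\times S_yM$, and $2n$ of the vectors $(-v,v')$ form a basis of $T_pM\oplus T_yM$. This persists under small changes of $(p,y,g)$. The lemma follows from \eqref{ends} and the compactness of $\overline\cS\times\overline\cR$.
\end{proof}

\subsection{Singly scattered waves}
We call a tensor $f$ \emph{solenoidal} if $\dv_{g_0}f=0$. Condition \eqref{V} for $g_0$ gives the following elliptic estimate.

\begin{proposition}\label{prop:elliptic}
There are $T_2>0$, an integer $s>n/2+1$, and finitely many linear operators $\cA^{(i)}$ from tensors to functions on $M$, depending on $g$, such that
\begin{equation}\label{Abounds}
\|\cA^{(i)}h\|_{H^{-3}}\leq C\|B^{T_2}h\|_1,\qquad\|\cA^{(i)}h\|_{H^{s+1}}\leq C\|h\|_{H^{s+1}}
\end{equation}
for all $h$. Moreover, if $h=f+\cL_Xg$ with $f$ solenoidal, then
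\begin{equation}\label{elliptic}
\|f\|_{H^s}\leq C\Big(\sum_i\|\cA^{(i)}h\|_{H^s}+\|f\|_{C^0}+\|X\|_{C^0(\Omega)}\Big).
\end{equation}
\end{proposition}

\begin{proof}
We use the calculus of Fourier integral operators associated with canonical graphs \cite[Chapter 25]{Hor}. Until the last paragraph, $g=g_0$.

\emph{Step 1: the operator of an admissible direction.} Let $\xi$ be admissible for $(x,\zeta)$. Put $\gamma_1(t)=\gamma_\xi(t+t_-)$, $\gamma_2(t)=\gamma_{\sigma\xi}(t+t_-)$ and $\ell=t_+-t_-$. Let $t_0=-t_-,t_1,\dots,t_J$ be the times in $(0,\ell)$ at which $\gamma_1=\gamma_2$.

Choose $\eps>0$ so that all $t_j$ lie in $(2\eps,\ell-2\eps)$, while $\gamma_1([0,2\eps])\subset\cS$ and $\gamma_2([\ell-2\eps,\ell])\subset\cR$. Let $\chi\in C_0^\infty(\cS)$ and $\tilde\chi\in C_0^\infty(\cR)$ equal one near these two arcs. Let $\vartheta$ rise from $0$ to $1$ on $[\eps,2\eps]$, and put $\tilde\vartheta(t)=\vartheta(\ell-t)$.

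Let $P$ and $P'$ be classical pseudodifferential operators of orders $-3-(n-1)/2$ and $1$. We take them elliptic at $\dot\gamma_1(0)$ and $\dot\gamma_2(\ell)$, respectively, and microsupported in small conic neighbourhoods of these points. For a function $w$ on $M$, set
\[
u=e^{-it\omega}P\delta_{\gamma_1(0)},\quad v=e^{-i(t-\ell)\omega}P'w,\quad F=\chi\Box(\vartheta u),\quad F'=\tilde\chi\Box(\tilde\vartheta v).
\]
Define $\cA$ by $(\cA h,w)_{L^2}=((B^\ell h)F,F')_{L^2}$. Since $F\in H_0^1$ and $\|F'\|_{H^1}\leq C\|w\|_{H^3}$, the first bound in \eqref{Abounds} holds for $\cA$ when $T_2\geq\ell$.

\emph{Step 2: localization.} The singularities of $u$ and $v$ lie in thin tubes around the graphs of $\gamma_1$ and $\gamma_2$, and their time frequencies are non-zero. If either wave is multiplied by a smooth function compactly supported in $t$ and then integrated in $t$, the result is smooth. Also, $GF-\vartheta u$ is smooth, and $G^*F'-\tilde\vartheta v$ is a smoothing operator applied to $w$. By \eqref{identity}, modulo a smoothing operator,
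\[
\cA^*w=\sum_{j=0}^J\cA_j^*w,\qquad\cA_j^*w=\int\chi_j\,\cT(\bar u,v)\,dt .
\]
Here $\chi_j$ is a cutoff to a small neighbourhood of $(t_j,\gamma_1(t_j))$. We absorb the smoothing remainder into $\cA_0$.

The two tubes do not meet at the times when $F$ or $F'$ is non-zero. So the expressions $\int\nabla(GF)\overline{F'}\,dt$ and $\int\nabla F\,\overline{G^*F'}\,dt$ are smoothing in $w$. They are supported in $\Omega$, and \eqref{gauge} yields
\begin{equation}\label{Agauge}
\|\cA(\cL_Xg)\|_{H^s}\leq C_s\|X\|_{C^0(\Omega)}\qquad\text{for every }s.
\end{equation}

\emph{Step 3: one crossing.} There are no conjugate points. Hence, near the support of $\chi_j$ and modulo smooth functions,
\[
u(t,y)=\int_0^\infty e^{i\tau(r_j(y)-t)}a_j(y,\tau)\,d\tau .
\]
Here $r_j$ is the distance from the relevant lift of $\gamma_1(0)$, and $a_j$ is a classical symbol of order $-3$ that is elliptic on $\gamma_1$. It follows that $\cA_j^*w$ is the restriction of $P_jv$ to the hypersurface $\{t=r_j(y)\}$. The tensor-valued operator $P_j$ has order $-1$, and it is pseudodifferential in $t$ and differential in $y$. On waves, it acts as a pseudodifferential operator.

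Suppose that a ray of $v$, with frequency $\tau>0$ and unit direction $\eta'$, meets this hypersurface over $y$. Put $\xi'=\nabla r_j(y)$. The intersection is transversal, because
\[
1-\langle\xi',\eta'\rangle=\tfrac12|\xi'-\eta'|^2>0 .
\]
The restriction sends the ray to the covector $(y,\tau(\eta'-\xi'))$. The map $\tau\eta'\mapsto\tau(\eta'-\xi')$ has Jacobian $1-\langle\xi',\eta'\rangle$, so we obtain a local canonical diffeomorphism. Restricting a half-wave to the hypersurface is thus, microlocally, an elliptic Fourier integral operator of order zero.

Consequently, $\cA_j$ is a Fourier integral operator of order zero associated with a canonical graph. This proves the second bound in \eqref{Abounds}. The principal symbol of $\cT(\bar u,v)$ is $\tau^2(\xi'\odot\eta'+\frac14|\xi'-\eta'|^2g)$. So the symbol of $\cA_0$ at $(x,\zeta)$ is a non-zero multiple of the functional
\[
e_\xi(h)=h(\xi,\sigma\xi)+\tfrac14|\xi-\sigma\xi|^2\tr h .
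\]

\emph{Step 4: comparison of the crossings.} The canonical transformation of $\cA_j$ divides the length of a covector by the deflection $\lambda_j=|\xi'-\eta'|$. By Egorov's theorem, $\cA_j^*(1-\Delta_g)^s\cA_j$ is a pseudodifferential operator with principal symbol
\[
|\zeta'|^{2s}\,\lambda_j(y,\zeta')^{-2s}\,m_j(y,\zeta').
\]
Here $m_j\geq0$ is the principal symbol of $\cA_j^*\cA_j$, which does not depend on $s$.

Since $\xi$ is admissible, we may take the microsupports of $P$ and $P'$ so small that the following holds for some $\lambda>0$ and $\varrho>1$. We have $\lambda_0<\lambda$ on the support of $m_0$, and $\lambda_j>\varrho\lambda$ on the support of $m_j$ for $j\geq1$. Then
\[
\lambda^{2s}\|\cA f\|_{H^s}^2\geq\lambda^{2s}\Big(\tfrac12\|\cA_0f\|_{H^s}^2-J\sum_{j=1}^J\|\cA_jf\|_{H^s}^2\Big)=(Wf,f)_{L^2},
\]
where the principal symbol of $W$ is bounded below by
\begin{equation}\label{symbol}
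|\zeta'|^{2s}\big(\tfrac12m_0-C\varrho^{-2s}\big),\qquad\text{with $C$ independent of $s$.}
\end{equation}

\emph{Step 5: ellipticity.} Let $h$ be a complex symmetric tensor at $x$ with $h\zeta=0$. If $z$ is the projection of $\xi$ to $\zeta^\perp$, then
\[
e_\xi(h)=h(z,z)+(1-|z|^2)\tr h .
\]
Suppose that this vanishes for all admissible $\xi$. By \eqref{V}, the polynomial on the right vanishes identically. Taking $z=0$ gives $\tr h=0$, and then $h=0$. Thus finitely many of the functionals $e_\xi$, together with $h\mapsto h\zeta$, have no common kernel.

By compactness of $SM$, there are finitely many operators $\cA^{(i)}$ as in Step 1, and a number $c>0$, such that
\[
\sum_i\tfrac12\langle m_0^{(i)}(y,\zeta')h,h\rangle+|h\zeta'|^2\geq c|h|^2,\qquad(y,\zeta')\in SM.
\]
Let $T_2$ be the largest of their lengths $\ell$. Now fix $s>n/2+1$ so large that the error terms $C\varrho^{-2s}$ in \eqref{symbol} add up to less than $c/2$. G\aa rding's inequality gives
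\[
\|f\|_{H^s}^2\leq C\Big(\sum_i\|\cA^{(i)}f\|_{H^s}^2+\|\dv_{g_0}f\|_{H^{s-1}}^2+\|f\|_{L^2}^2\Big).
\]
Together with \eqref{Agauge}, this proves \eqref{elliptic}.

For $g$ near $g_0$, keep the source points, the operators $P,P'$ and the cutoffs fixed, and propagate the waves with $g$. Only finitely many rays of finite length were used. The phases, symbols and smoothing remainders above depend continuously on $g$ in the $C^\infty$ topology, and all strict inequalities persist. The estimates are therefore uniform in a neighbourhood of $g_0$.
\end{proof}

\subsection{Stability of the linearized problem}
We use the following theorem of tensor tomography. \emph{On a closed manifold of negative curvature, a solenoidal symmetric $2$-tensor of class $C^1$ vanishes if its integrals over all closed geodesics vanish.} It is due to Guillemin and Kazhdan \cite{GK} and to Croke and Sharafutdinov \cite{CS}. For H\"older continuous tensors, see \cite{GL}.

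\begin{proposition}\label{prop:linear}
There are $T>0$, an integer $l$, and a neighbourhood of $g_0$ with the following property. For each $N\geq1$ there are $\kappa\in(0,1)$ and $C$ such that
\[
\|f\|_{C^0}+\|X\|_{C^0(\Omega)}\leq C\|B^Th\|_N^\kappa\,\|h\|_{C^l}^{1-\kappa}
\]
for all $g$ in the neighbourhood and all $h=f+\cL_Xg$, where $f$ and $X$ are smooth and $f$ is solenoidal.
\end{proposition}

\begin{proof}
We first show that, for some $T_3$ and all $g$ near $g_0$,
\begin{equation}\label{lipschitz}
\|f\|_{H^s}+\|X\|_{C^0(\Omega)}\leq C\Big(\sum_i\|\cA^{(i)}h\|_{H^s}+I_{T_3}(h)\Big).
\end{equation}
Otherwise there are $g_j\to g_0$ in $C^\infty$ and pairs $(f_j,X_j)$ for which the left side equals one, while the bracket, taken with $T_3=j$, tends to zero. By \eqref{elliptic} and Lemma \ref{lem:X}, the norms $\|f_j\|_{C^0}$ stay away from zero. Since $s>n/2+1$, a subsequence of $f_j$ converges in $C^1$ to a solenoidal tensor $f\neq0$.

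Each $g_0$-geodesic $\gamma$ from $\cS$ to $\cR$ is a limit of $g_j$-geodesics with the same endpoints. Passing to the limit in \eqref{ends} gives $|\int_\gamma f|\leq C$, with $C$ independent of $\gamma$.

Let $\gamma_0$ be a closed geodesic, and let $\alpha\in\Gamma$ translate a lift of $\gamma_0$ by one period. Take $p\in\cS$ and $y\in\cR$, and let $\gamma_j$ be the projection of the geodesic from $\tilde p$ to $\alpha^j\tilde y$. In negative curvature, the distance in $SM$ from $\dot\gamma_j$ to $\dot\gamma_0$ decays exponentially with the distance to the nearer end of $\gamma_j$. Hence
\[
\int_{\gamma_j}f=j\int_{\gamma_0}f+O(1).
\]
The left side is bounded, so $\int_{\gamma_0}f=0$. This forces $f=0$, a contradiction, and \eqref{lipschitz} is proved.

Let $T=\max(T_2,T_3+2)$ and $l=s+1$. We estimate the first term on the right of \eqref{lipschitz} by interpolating between the two bounds in \eqref{Abounds}, and the second by Lemma \ref{lem:xray}. This proves the proposition for $N=1$. For general $N$, combine Lemma \ref{lem:taylor} with the interpolation inequality $\|B^Th\|_1\leq C\|B^Th\|_N^{1/N}\|B^Th\|_0^{1-1/N}$.
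\end{proof}

\section{Stable determination of the manifold}\label{sec:nonlin}

In this section we deduce the main results from Proposition \ref{prop:linear}.

\subsection{From the linearized estimate to the metric}
We use Ebin's slice theorem \cite{Eb} in the following form, for which see also \cite{GL}. \emph{Let $g_0$ have negative curvature and let $j\geq1$. For every smooth $g$ sufficiently close to $g_0$ in $C^\infty$, there is a smooth diffeomorphism $\psi$ such that $\psi^*g$ is solenoidal, and $\psi\to\mathrm{id}$ in $C^j$ as $g\to g_0$.}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose small balls $\cS_0\Subset\cS$ and $\cR_0\Subset\cR$ with disjoint closures. Let $\Omega$, $T$, $l$ and $\kappa$ be as in Proposition \ref{prop:linear} for these balls. Put $\delta=\|\Lambda^T_{g_1}-\Lambda^T_{g_2}\|_N$. Every $C^\infty$-neighbourhood of $g_0$ contains a $C^k$-ball of smooth metrics, so we may assume that $g_1$ and $g_2$ are as close to $g_0$ in $C^\infty$ as we wish.

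Choose $\psi_1$ near the identity so that $\psi_1^*g_1$ is solenoidal. It maps $\cS_0$ into $\cS$ and $\cR_0$ into $\cR$. Replace both metrics by their pullbacks under $\psi_1$, and replace $\cS,\cR$ by $\cS_0,\cR_0$. This multiplies $\delta$ by at most a constant. We may thus assume that $g_1$ is solenoidal.

Next choose $\psi_2$ near the identity so that $f=\psi_2^*g_2-g_1$ is solenoidal. For a small vector field $X$, let $\exp X$ be the diffeomorphism $y\mapsto\exp^{g_0}_yX(y)$. Write $\psi_2^{-1}=\exp X_0$. Using a linear extension operator, choose $X$ with $X=X_0$ on $\Omega$ and $\|X\|_{C^j(M)}\leq C_j\|X_0\|_{C^j(\Omega)}$ for all $j$. The diffeomorphism $\psi=\psi_2\circ\exp X$ is the identity on $\Omega$. Hence
\[
\Lambda^T_{\psi^*g_2}=\Lambda^T_{g_2},\qquad\psi^*g_2=(\exp X)^*(g_1+f).
\]
Put $h=f+\cL_Xg_1$ and $\eta_j=\|f\|_{C^j}+\|X\|_{C^j(\Omega)}$. By Taylor's formula,
\[
\|\psi^*g_2-g_1-h\|_{C^1}\leq C\eta_2^2,\qquad\|\psi^*g_2-g_1\|_{C^m}\leq C\eta_{m+1}.
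\]
Lemma \ref{lem:taylor}, with $g=g_1$, gives $\|B^Th\|_N\leq C(\delta+\eta_2^2)$. By Proposition \ref{prop:linear},
\[
\eta_0\leq C(\delta+\eta_2^2)^\kappa\,\eta_{l+1}^{1-\kappa}.
\]

Fix a small $\beta>0$. We may assume that $\eta_{j'}\leq1$ for an arbitrarily large fixed $j'$. Interpolation then gives $\eta_j\leq C\eta_0^{1-\beta}$ for $j\leq\max(l,m)+1$. It follows that
\[
\eta_0^{1+\beta/\kappa}\leq C\delta+C\eta_0^{2-2\beta}.
\]
If $1+\beta/\kappa<2-2\beta$, the last term can be absorbed after shrinking the neighbourhood. Therefore
\[
\|\psi^*g_2-g_1\|_{C^m}\leq C\delta^{(1-\beta)/(1+\beta/\kappa)}.
\]
For small $\beta$, the exponent exceeds $\mu$.
\end{proof}

\subsection{The global estimate}
We need the following uniqueness theorem.

\begin{theorem}[\cite{HLOS,LNOY,Yl}]\label{thm:unique}
Let $M_1$ and $M_2$ be closed connected Riemannian manifolds. Suppose that their source-to-solution operators agree for all times under diffeomorphisms $\cS_1\to\cS_2$ and $\cR_1\to\cR_2$. Assume one of the following:
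\begin{itemize}
\item[(a)] $\cS_i=\cR_i$ and the two diffeomorphisms coincide;
\item[(b)] there is $c>0$ such that every normalized eigenfunction of $M_1$ has $L^2$ norm at least $c$ on both $\cS_1$ and $\cR_1$.
\end{itemize}
Then the two diffeomorphisms extend to a single isometry $M_1\to M_2$.
\end{theorem}

Case (a) is due to Helin, Lassas, Oksanen and Saksala \cite{HLOS}. Uniqueness under a bound of type (b) is due to Lassas, Nursultanov, Oksanen and Ylinen \cite{LNOY}. The form stated here, which includes the extension property and needs no bound on $M_2$, is in \cite{Yl}; for (a) see also \cite{HL}. By \cite{DJN}, condition (b) holds for all non-empty open sets on a closed surface of negative curvature.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Suppose that for every $j$ some pair of manifolds violates the statement with $T=C=j$ and $\delta_0=1/j$. By Cheeger--Gromov compactness, we may pass to a subsequence and pull back by diffeomorphisms so that both sequences of metrics converge in $C^\infty$, together with their normal coordinates. The first limit has negative curvature, and the two limits have equal data for all times.

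By Theorem \ref{thm:unique}, we can identify both limits, including their coordinates, with one manifold $(M,g_0)$. Choose small balls compactly contained in the limiting source and receiver sets, with disjoint closures. After further pullbacks by diffeomorphisms tending to the identity in $C^\infty$, the coordinates of the $j$th pair agree with the limiting coordinates on these balls. Theorem \ref{thm:local} for these balls now gives \eqref{main} for all large $j$, with a constant independent of $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spectral}]
On each manifold,
\[
u^F(t)=\sum_j\int_0^t\frac{\sin((t-t')\sqrt{\lambda_j})}{\sqrt{\lambda_j}}\,(F(t'),\phi_j)_{L^2}\,dt'\;\phi_j .
\]
For $0\leq t\leq T$, the function $\sin(t\sqrt\lambda)/\sqrt\lambda$ is uniformly bounded and Lipschitz in $\lambda\geq0$. The sums over $j\leq J$ therefore differ by $O(J\delta)$ in $\|\cdot\|_0$. Uniformly in $\mathcal M$ we have $\lambda_{J+1}\geq cJ^{2/n}$, so both tails are $O(J^{-N})$ in $\|\cdot\|_{nN}$. Apply Theorem \ref{thm:global} with $nN$ in place of $N$.
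\end{proof}

We end by showing that Theorem \ref{thm:local} does not extend to non-positive curvature.

\begin{example}\label{ex:torus}
Let $M=(\mathbb R/2\pi\mathbb Z)^2$, $\cS=\{|x|<1/2\}$ and $\cR=\{|x-\pi|<1/2\}$. Choose a smooth function $\beta(x)\not\equiv0$ that vanishes on both strips and satisfies $\beta(x+\pi)=-\beta(x)$ and $\int_0^\pi\beta=0$. Let $g_\eps=dx^2+e^{2\eps\beta(x)}dy^2$.

On the $k$th Fourier mode in $y$, conjugation by $e^{\eps\beta/2}$ turns $-\Delta_{g_\eps}$ into
\[
-\partial_x^2+k^2+\eps V+O(\eps^2),\qquad V=\beta''/2-2k^2\beta .
\]
The function $V$ has the same three properties as $\beta$. The Green function of $-\partial_x^2+z^2$ on the circle is a multiple of $K(x,x')=\cosh z(|x-x'|-\pi)$. For $|x|<1/2$, $|x'-\pi|<1/2$ and $1/2\leq t\leq\pi-1/2$, we have
\[
K(x,t)K(t,x')-K(x,t+\pi)K(t+\pi,x')=\tfrac12\big(\cosh z(x'-x-2\pi)-\cosh z(x'-x)\big).
\]
The right side does not depend on $t$. Hence $\int_0^{2\pi}K(x,t)V(t)K(t,x')\,dt=0$, so the Laplace transform of the linearized data vanishes. Lemma \ref{lem:taylor}, which does not use the curvature assumption, gives $\|\Lambda^T_{g_\eps}-\Lambda^T_{g_0}\|_1=O(\eps^2)$ for every $T$.

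On the other hand, the Gauss curvature of $g_\eps$ is $-\eps\beta''+O(\eps^2)$. So $\|\psi^*g_\eps-g_0\|_{C^2}\geq c\eps$ for every diffeomorphism $\psi$. Thus \eqref{main} fails for $m=2$ and every $\mu>1/2$.
\end{example}

\end{document}
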